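\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\Lup}{L_1^{\mathrm{up}}}
\newcommand{\Ldown}{L_1^{\mathrm{down}}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\pleq}{\preccurlyeq}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\lk}{lk}
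\DeclareMathOperator{\tip}{tip}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\polylog}{polylog}

\title{Nearly-Linear Time $1$-Laplacian Solvers for Well-Shaped Simplicial Complexes: Beyond Hollowings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that linear systems in the $1$-Laplacian of a well-shaped simplicial complex, meaning a mesh of tetrahedra of bounded aspect ratio in $\R^3$, can be solved to high precision in nearly-linear time. Earlier nearly-linear time solvers need a collapsing sequence and a small first Betti number (Cohen, Fasy, Miller, Nayyeri, Peng, and Walkington [SODA'2014], Black, Maxwell, Nayyeri, and Winkelman [SODA'2022], Black and Nayyeri [ICALP'2022]). Ding and Zhang [ESA'2023] removed both requirements for well-shaped complexes that have a special division called an $r$-hollowing, with runtime $O(n^{8/5}\log(n/\eps))$ for $n$ simplexes and error $\eps$.

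Our randomized solver runs in time $O(n\polylog(n)\log(1/\eps))$ and \emph{needs no hollowing}. It also handles arbitrary subcomplexes and polynomially bounded weights. We use the Gauss linking integral to precondition the up-Laplacian by a product of two graph projections and a kernel matrix. We then invert the resulting system by a recursion that combines multipole expansions with sparsified Schur complements.
\end{abstract}

\newpage
{\small\tableofcontents}
\newpage

\section{Introduction}

The $1$-Laplacian of a simplicial complex $\calK$ acts on edge flows much as the graph Laplacian acts on vertex potentials. Let $\partial_1$ and $\partial_2$ be the boundary operators from edges to vertices and from triangles to edges, and let $W_0,W_2$ be diagonal matrices of vertex and triangle weights. The $1$-Laplacian is
\[
L_1=\partial_2W_2\partial_2^\top+\partial_1^\top W_0\partial_1 .
\]
The dimension of its kernel is the first Betti number $\beta$ of $\calK$, which can be proportional to the size of $\calK$ even in $\R^3$.

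Systems in graph Laplacians can be solved in nearly-linear time \cite{ST14,KS16}. Systems in general $1$-Laplacians are as hard as general sparse systems \cite{DKPZ22}, for which the best known bound is about quadratic \cite{Kel26}. Work on fast solvers has therefore concentrated on complexes in $\R^3$. Cohen, Fasy, Miller, Nayyeri, Peng, and Walkington \cite{CFM14} gave a nearly-linear time solver for such complexes when a collapsing sequence is known. Black, Maxwell, Nayyeri, and Winkelman \cite{BMNW22} extended it to subcomplexes with $\beta=0$. Black and Nayyeri \cite{BN22} allowed all subcomplexes, at the price of a factor $\beta^3$ in the runtime.

A second line of work assumes that the tetrahedra have bounded aspect ratios. Given separators of size $O(n^{2/3})$, Nested Dissection takes $O(n^2)$ time \cite{LRT79,MT90}. Ding and Zhang \cite{DZ23}, building on Incomplete Nested Dissection \cite{KPSZ18}, obtained the runtime
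\[
O\big(nr+n^{4/3}r^{5/18}\log(n/\eps)+n^2r^{-2/3}\big),
\]
which is $O(n^{8/5}\log(n/\eps))$ at the best $r$. Their solver needs an \emph{$r$-hollowing}: a division into regions of size $O(r)$, each enclosed by a triangulated spherical shell inside the complex. Many complexes, such as a cubic scaffold of thin rods, contain no such shells. One can also run Nested Dissection with fast matrix multiplication, in time $n^{2\omega/3+o(1)}$ \cite{LRT79,AY13}. This is $O(n^{1.582})$ for $\omega<2.372$ \cite{ADV25}, and $n^{3/2+o(1)}$ with the bound $\omega\le 9/4$ announced in \cite{Ope26}. When $\beta$ is large, all of these bounds are far from linear. This leads to the question:
\begin{quote}
Do bounded aspect ratios \emph{alone} suffice for solving $1$-Laplacian systems in \emph{nearly-linear time}?
\end{quote}

\subsection{Our Results}

We answer the question affirmatively. Call a complex \emph{well-shaped} if it consists of tetrahedra of $O(1)$ aspect ratio, linearly embedded in $\R^3$, together with their faces.

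\begin{theorem}[Informal statement]\label{thm:informal}
Let $\calX$ be a well-shaped complex with $n$ simplexes, and let $\calK$ be $\calX$ or any subcomplex of it, with weights between $n^{-O(1)}$ and $n^{O(1)}$. With high probability, we can solve a system in the $1$-Laplacian of $\calK$ within error $\eps$ in time $O(n\polylog(n)\log(1/\eps))$.
\end{theorem}

Theorem~\ref{thm:informal} covers every instance of Theorems 1.1 and 1.2 of \cite{DZ23}, with the same error guarantee, and lowers the exponent from $8/5$ to $1$. The complex need not be a manifold. Its holes and tunnels are unrestricted, and the sizes of its tetrahedra may vary exponentially. When the ambient complex is well-shaped, the theorem also removes the factor $\beta^3$ and the collapsing sequence from \cite{BN22}.

We derive Theorem~\ref{thm:informal} from a solver for shifted up-Laplacians, in which weights may vanish and may jump arbitrarily between neighboring triangles.

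\begin{theorem}[Informal statement]\label{thm:informal2}
Let $\calX$ be a well-shaped complex with $n$ simplexes, and let $W$ be diagonal with entries in $[0,n^{O(1)}]$. With high probability, we can solve a system in $I+\partial_2W\partial_2^\top$ within error $\eps$ in time $O(n\polylog(n)\log(1/\eps))$.
\end{theorem}

As in \cite{DZ23}, runtimes count exact operations on real numbers. The power of $\log n$ is large, and we have not tried to reduce it. We do not treat badly shaped complexes, which \cite{BN22} allows, or the glued unions of \cite[Theorem 1.3]{DZ23}, which need not embed in $\R^3$.

\subsection{Motivations and Applications}

One $1$-Laplacian solve splits an edge flow into its gradient, curl, and harmonic parts. This Hodge decomposition is used in ranking \cite{JLYY11}, in graphics, and in topological data analysis; see the references in \cite{BN22}, where computing it in nearly-linear time is noted as an open question. Corollary~\ref{cor:hodge} does so for all well-shaped complexes.

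The matrix in Theorem~\ref{thm:informal2} is a discrete form of the operator $I+\operatorname{curl}w\operatorname{curl}$ of electromagnetics, whose standard preconditioner is due to Hiptmair and Xu \cite{HX07}. Two-level methods have been designed to be robust to the topology of the domain \cite{BDNT23} and to jumps in $w$ \cite{SBF26}. We know of no earlier nearly-linear bound on the total work that is uniform in both. In contrast, the indefinite time-harmonic Maxwell equations can encode general sparse systems \cite{Aug26}.

\paragraph*{Organization of the Remaining Paper}
Section~\ref{sec:prelim} collects background, and Section~\ref{sec:main} states the main theorems. Section~\ref{sec:overview} describes the algorithm and its three key lemmas, which are proved in Sections~\ref{sec:link}, \ref{sec:factor}, and~\ref{sec:graded}. Section~\ref{sec:final} completes the $1$-Laplacian solver.

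\section{Preliminaries}\label{sec:prelim}

Arithmetic operations, comparisons, square roots, and uniform random draws on real numbers take unit time. Throughout, $N\ge n$ is a parameter that bounds the weights and exceeds a large constant. The notation $\Otil(\cdot)$ hides factors $\polylog(N)$. \emph{With high probability} (w.h.p.) means with probability at least $1-N^{-\gamma}$ for any fixed $\gamma$. We make $N^{O(1)}$ calls to randomized subroutines and condition on all of them succeeding. Hidden constants may depend on the aspect ratio bound.

\subsection{Background of Linear Algebra}

We write $\norm{\cdot}$ for the Euclidean norm and its operator norm, and $A^\dagger$ for the pseudo-inverse. Projections are orthogonal. For positive semidefinite (PSD) matrices, $A\approx_\eta A'$ means $e^{-\eta}A'\pleq A\pleq e^{\eta}A'$. The facts in this subsection are standard, and Appendix~\ref{app:la} proves them.

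\paragraph*{Graphs and Cycle Projections}
Graphs are oriented and may have parallel edges and loops. A \emph{circulation} is a flow with zero net flow at every vertex. Given positive edge weights, the \emph{incidence matrix} $B$ has the row $\sqrt{w}(\mathbf 1_v-\mathbf 1_u)^\top$ for an edge $(u,v)$ of weight $w$. A loop is just a zero row, and we regard it as having no endpoints. The Laplacian is $L=B^\top B$. The \emph{cycle projection} $P=I-BL^\dagger B^\top$ is the projection onto $\ker(B^\top)$.

\begin{theorem}[Laplacian solver \cite{ST14,KS16}]\label{thm:lap}
Let $L$ be the Laplacian of a graph with $m\le N^{O(1)}$ edges of arbitrary positive weights, and let $0<\delta<1/2$. After $\Otil(m)$ preprocessing time, w.h.p.\ we can apply a fixed symmetric matrix $Z\approx_\delta L^\dagger$ to any vector in time $\Otil(m\log(1/\delta))$.
\end{theorem}

In particular $\norm{(I-BZB^\top)-P}=O(\delta)$, whatever the weights are.

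\paragraph*{Schur Complement}
The Schur complement $\Sc[L]_S$ of $L$ onto a vertex set $S$ is defined by $\psi^\top\Sc[L]_S\psi=\min\{\phi^\top L\phi:\phi[S]=\psi\}$. We pad it with zeros when convenient.

\begin{fact}\label{fact:schur}
A vector $u$ supported on $S$ lies in $\im(L)$ if and only if it lies in $\im(\Sc[L]_S)$. In that case $u^\top L^\dagger u=u^\top\Sc[L]_S^\dagger u$.
\end{fact}

\begin{theorem}[Sparsified Schur complement \cite{DKP17}]\label{thm:schur}
Given the Laplacian $L$ of a graph with $m\le N^{O(1)}$ edges of arbitrary positive weights, a vertex set $S$, and $0<\eta\le1/2$, w.h.p.\ we can compute in time $\Otil(m\eta^{-2})$ a graph on $S$ with $\Otil(|S|\eta^{-2})$ edges whose Laplacian $\widehat L$ satisfies $\widehat L\approx_\eta\Sc[L]_S$.
\end{theorem}

For a disconnected graph, both theorems are applied to each component.

\paragraph*{Solving Linear Equations}
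Most of our matrices are applied only approximately, in the following sense.

\begin{definition}[Cost]
A matrix $A$ has \emph{cost $m$} if for every fixed $\gamma$, after $\Otil(m)$ preprocessing time, w.h.p.\ we have a fixed matrix $\widetilde A$ with $\|\widetilde A-A\|\le N^{-\gamma}$ such that $\widetilde A$ and $\widetilde A^\top$ can be applied to any vector in time $\Otil(m)$.
\end{definition}

If $A$ is symmetric, we take $\widetilde A$ symmetric by averaging it with its transpose. A sum or product of $O(1)$ matrices of cost $m$ and norm $N^{O(1)}$ has cost $m$. The cycle projection of a graph with $m$ edges has cost $m$.

\begin{fact}[Richardson iteration]\label{fact:rich}
Let $A$ and $Z$ be positive definite matrices of cost $m$, with $\norm{A},\norm{A^{-1}}\le N^{O(1)}$. If $\kappa^{-1}A^{-1}\pleq Z\pleq A^{-1}$ for a known $\kappa=\Otil(1)$, then $A^{-1}$ has cost $m$.
\end{fact}

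\begin{fact}\label{fact:perturb}
If $\norm{M-M'}\le\eta\sigma$, then $\sigma^2I+MM^\top\approx_{2\eta}\sigma^2I+M'M'^\top$.
\end{fact}

\subsection{Background of Topology}

\paragraph*{Well-Shaped Complexes}
The \emph{aspect ratio} of a tetrahedron is the ratio of the radii of its smallest enclosing ball and its inscribed ball. A \emph{well-shaped complex} $\calX$ is a geometric simplicial complex in $\R^3$, given with vertex coordinates, in which every simplex is a face of a tetrahedron and every tetrahedron has aspect ratio $O(1)$. We write $E$ and $F$ for its sets of oriented edges and triangles. A triangle is \emph{exterior} if it lies in only one tetrahedron.

Let $h_T$ be the diameter of a tetrahedron $T$. All edges and altitudes of $T$ have length $\Theta(h_T)$, so tetrahedra that share an edge have comparable diameters. We call $\calX$ \emph{edge-connected} if its tetrahedra are connected under the relation of sharing an edge.

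\begin{lemma}[Packing]\label{lem:pack}
For $0<t\le s$, a cube of side $O(s)$ meets $O((s/t)^3)$ tetrahedra of diameter at least $t$. In particular, every vertex lies in $O(1)$ tetrahedra.
\end{lemma}

\begin{proof}
Shrink each such tetrahedron to diameter $t$ about one of its points in the cube. The copies have disjoint interiors and volume $\Omega(t^3)$, and they lie in a cube of side $O(s)$. For the last statement, take a tiny cube around the vertex and $t=s$.
\end{proof}

\paragraph*{Hodge Decomposition and Combinatorial Laplacians}
The boundary operators are $\partial_1[u,v]=v-u$ and $\partial_2[u,v,w]=[v,w]-[u,w]+[u,v]$. Put $\Lup=\partial_2W_2\partial_2^\top$ and $\Ldown=\partial_1^\top W_0\partial_1$, so that $L_1=\Lup+\Ldown$. Since $\partial_1\partial_2=0$, we have $\Lup\Ldown=0$, and the space of edge flows is the orthogonal sum $\im(\partial_2)\oplus\im(\partial_1^\top)\oplus\ker(L_1)$. We write $\Pi_1$ for the projection onto $\im(L_1)$.

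\paragraph*{Linking Numbers}
For disjoint oriented polygonal paths $\pi,\pi'$ in $\R^3$, the Gauss integral is
\begin{equation}\label{eq:gauss}
\lk(\pi,\pi')=\frac1{|\mathbb S^2|}\int_{x\in\pi}\int_{x'\in\pi'}\frac{(x-x')\cdot(dx\times dx')}{\norm{x-x'}^3},
\end{equation}
where $|\mathbb S^2|$ is the area of the unit sphere. For closed paths this is the linking number, which has the following classical properties \cite[Section 5D]{Rol76}. It is symmetric. It is invariant under homotopies that keep the two paths disjoint from each other. If $\pi$ bounds an oriented flat disc that $\pi'$ crosses transversally, it equals the signed number of crossings.

A \emph{drawing} of a graph maps each vertex to a point and each edge to a polygonal path between the images of its endpoints. A drawing may intersect itself. Given disjoint drawings of two graphs, their \emph{linking matrix} $\Lambda$ has as its $(e,a)$ entry the integral \eqref{eq:gauss} over the paths of $e$ and $a$. By bilinearity, for circulations $z$ and $J$ in the two graphs, $z^\top\Lambda J$ is invariant under homotopies that keep the two drawings disjoint.

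\section{Main Theorems}\label{sec:main}

The precise versions of Theorems~\ref{thm:informal} and~\ref{thm:informal2} are below.

\begin{theorem}\label{thm:main}
Let $\calX$ be a well-shaped complex with $n\le N$ simplexes. Let $\calK\subseteq\calX$ be a subcomplex with vertex and triangle weights in $[1/N,N]$, and let $L_1$ be its $1$-Laplacian. Given any vector $b$ and $0<\eps<1/2$, w.h.p.\ we can find $\tilde x$ with
\[
\norm{L_1\tilde x-\Pi_1b}\le\eps\norm{\Pi_1b}
\]
in time $\Otil(n\log(1/\eps))$.
\end{theorem}

\begin{corollary}\label{cor:hodge}
In the same time, we can compute each of the three Hodge components of $b$ within error $\eps\norm{\Pi_1b}$.
\end{corollary}

We prove both statements in Section~\ref{sec:final}, using the next theorem.

\begin{theorem}\label{thm:shift}
Let $\calX$ be a well-shaped complex with $n\le N$ simplexes, let $W$ be diagonal with entries in $[0,N]$, and let $A=I+\partial_2W\partial_2^\top$. Then $A^{-1}$ has cost $n$. Moreover, given $b$ and $0<\eps<1/2$, w.h.p.\ we can find $\tilde x$ with $\norm{A\tilde x-b}\le\eps\norm b$ in time $\Otil(n\log(1/\eps))$.
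\end{theorem}

\section{Algorithm Overview}\label{sec:overview}

The solvers of \cite{BN22,DZ23} spend their time on projecting onto $\im(\partial_2)$. We avoid this projection by inverting a slightly shifted up-Laplacian. This section states three lemmas and derives Theorem~\ref{thm:shift} from them.

Every edge and triangle of $\calX$ belongs to exactly one edge-connected component, and the sizes of the components sum to $O(n)$. So $\partial_2$ is block diagonal, and we may treat the components separately, with the same $N$. \emph{From here through Section~\ref{sec:graded}, $\calX$ is edge-connected.}

\subsection{Preconditioner for the Up-Laplacian}

By Amp\`ere's law, the integral of a magnetic field around a triangle equals the current through it. Thus computing the field of a current inverts $\partial_2^\top$. We let the currents run in a dual graph $\Gamma$, which has an arc through every triangle and additional arcs along the outside of $\calX$. We measure the field along a graph $G$ that is essentially the $1$-skeleton.

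In Section~\ref{sec:link} we construct, in $O(n)$ time, these two graphs and disjoint random drawings of them. The edge set of $G$ is $E$. The edges of $\Gamma$ are called \emph{arcs}, and they include a copy of $F$. Let $\Lambda$ be the linking matrix. Let $R$ be the diagonal matrix with entry $1+W[f,f]$ for $f\in F$ and entry $1$ for the other arcs. Let $P_G$ be the cycle projection of $G$ with unit weights, and $P_\Gamma$ that of $\Gamma$ with weights $R^{-1}$.

\begin{lemma}[Linking preconditioner]\label{lem:precond}
The matrix $M=P_G\Lambda R^{-1/2}P_\Gamma$ satisfies $\im(M)=\im(P_G)$ and
\[
\partial_2W\partial_2^\top\pleq(MM^\top)^\dagger\pleq\partial_2W\partial_2^\top+O(1)\cdot I .
\]
\end{lemma}

Dual graphs were already used for $1$-Laplacians in \cite{CFM14}. Linking numbers were used in \cite{ABGV13,ABGS14} to construct cohomology bases and bounding surfaces in meshes. Our preconditioner has the form of an auxiliary space preconditioner \cite{HX07}, with the circulations of $\Gamma$ as the auxiliary space.

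\subsection{Factorization of the Linking Matrix}

It remains to invert $I+MM^\top$. The matrix $\Lambda$ is dense, but the expansions of the fast multipole method \cite{GR87} write it as a product $UV^\top$ of sparse matrices. We need to know more: only a few columns of $U$ and $V$ are large, and those columns can be separated by small cuts.

Given a partition of the edges of a graph into \emph{pieces}, a \emph{terminal} of a piece is a vertex that it shares with another piece. The \emph{size} of the partition is the sum, over the pieces, of one plus the number of terminals. Given a matrix with rows indexed by the edges, a piece \emph{uses} a column if that column is nonzero on one of its edges.

\begin{definition}[Graded matrix]\label{def:graded}
Let $U$ be a matrix whose rows are indexed by the $O(n)$ edges of a graph. Let $C_0\supseteq C_1\supseteq\dots\supseteq C_D=\emptyset$ be sets of columns, where $C_0$ contains all columns, $D\ge1$, and $2^D=O(n)$. We call $U$ \emph{graded} by $(C_j)$ if it comes with edge partitions $\calP_1,\dots,\calP_D$, each refining the next, such that:
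\begin{enumerate}
\item each row has $\Otil(1)$ nonzeros, and $\norm{U[:,C_j\setminus C_{j+1}]}^2=\Otil(2^j)$ for all $j<D$;
\item each piece of $\calP_j$ uses $\Otil(1)$ columns of $C_j$;
\item $\calP_j$ has size $\Otil(n/2^j)$.
\end{enumerate}
\end{definition}

\begin{lemma}[Graded factorization]\label{lem:factor}
For every fixed $\gamma$, w.h.p.\ we can compute in time $\Otil(n)$ matrices $U$ on $G$ and $V$ on $\Gamma$, graded by the same column sets, with $\norm{\Lambda-UV^\top}\le N^{-\gamma}$.
\end{lemma}

\subsection{Solver for Graded Systems}

\begin{lemma}[Graded solver]\label{lem:graded}
Let $P,P'$ be the cycle projections of two graphs with $O(n)$ edges of arbitrary positive weights. Let $U,V$ be matrices on these graphs, graded by the same column sets, and let $M_0=PUV^\top P'$. Then $(I+M_0M_0^\top)^{-1}$ has cost $n$.
\end{lemma}

The idea is to raise the shift gradually. In $\sigma^2I+M_0M_0^\top$ with $\sigma=2^j\polylog(N)$, the columns outside $C_j$ are negligible. Once they are dropped, each piece of $\calP_j$ can be replaced by a sparse graph on its terminals and a few loops, leaving a system of size $\Otil(n/2^j)$. Doubling $\sigma$ thus halves the size, while changing the matrix by a factor of at most $4$. Two steps of Chebyshev iteration almost exactly make up for a factor of $4$. So each level makes two recursive calls to a level of half the size, and every level does $\Otil(n)$ work in total. This balance leaves no room for another constant factor per level, so all other approximations will have relative error $O(1/D)$.

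\subsection{Proof of Theorem \ref{thm:shift}}

\begin{algorithm}[ht]
\caption{\textsc{ShiftedUpSolver}$(\calX,W)$}\label{alg:solver}
\KwIn{An edge-connected well-shaped complex $\calX$ and triangle weights $W$}
\KwOut{An operator approximating $(I+\partial_2W\partial_2^\top)^{-1}$}
Construct and draw $G$ and $\Gamma$ (Section~\ref{sec:link}).

Compute graded $U,V$ with $UV^\top\approx\Lambda$ (Lemma~\ref{lem:factor}).

Build a solver for $I+M_0M_0^\top$, where $M_0=P_GU(R^{-1/2}V)^\top P_\Gamma$ (Lemma~\ref{lem:graded}).

\Return{\upshape Richardson iteration with the preconditioner $2I-P_G-(I+M_0M_0^\top)^{-1}$.}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
We follow Algorithm~\ref{alg:solver}. The diagonal entries of $R$ are at least $1$, so $R^{-1/2}V$ is graded and $\norm{M-M_0}\le N^{-\gamma}$. Since $\gamma$ is arbitrary, Lemma~\ref{lem:graded} and Fact~\ref{fact:perturb} show that $(I+MM^\top)^{-1}$ has cost $n$. Hence so does
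\[
Z=2I-P_G-(I+MM^\top)^{-1}.
\]
Recall that $\im(M)=\im(P_G)$. On $\ker(P_G)$ the matrix $Z$ is the identity. On an eigenvector of $MM^\top$ with eigenvalue $\lambda>0$ it acts as $\lambda/(1+\lambda)$. Thus $Z^{-1}=I+(MM^\top)^\dagger$, and Lemma~\ref{lem:precond} gives $A\pleq Z^{-1}\pleq O(1)\cdot A$. By Fact~\ref{fact:rich}, $A^{-1}$ has cost $n$.

Finally, take an approximation $\widetilde Z$ of $A^{-1}$ with $\|I-A\widetilde Z\|\le1/2$. Starting from $x=0$, each step $x\leftarrow x+\widetilde Z(b-Ax)$ at least halves the residual.
\end{proof}

\section{Preconditioning the Up-Laplacian}\label{sec:link}

In this section we define $G$, $\Gamma$, and their drawings, and we prove Lemma~\ref{lem:precond}. We also bound the spectral gap of the up-Laplacian.

\subsection{The Two Graphs}

\paragraph*{The Graph $G$}
Group the tetrahedra at a vertex $v$ into \emph{clusters}, the connected components of the relation ``share an edge containing $v$.'' The graph $G$ has one vertex for each cluster at each vertex of $\calX$. All tetrahedra containing an edge $e=[u,v]$ lie in one cluster at $u$ and one cluster at $v$, and in $G$ the edge $e$ joins these two clusters. The three edges of a triangle lie in a common tetrahedron, so they form a cycle in $G$. Hence
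\begin{equation}\label{eq:bdcycle}
\partial_2^\top P_G=\partial_2^\top .
\end{equation}
A cluster has $O(1)$ tetrahedra, and so their diameters are comparable.

\paragraph*{The Graph $\Gamma$}
The graph $\Gamma$ has one vertex for each tetrahedron and one for each exterior triangle. We think of the latter as lying on the side of the triangle that has no tetrahedron. Thus every triangle $f$ has a vertex of $\Gamma$ on each side. We join the two by a \emph{crossing arc}, also called $f$, directed along the normal given by the orientation of $f$.

The triangles containing an edge $e$ cut a small ball around an interior point of $e$ into wedges. Each wedge is either filled by a tetrahedron or empty. An empty wedge lies between two exterior triangles, and we join their vertices by a \emph{wedge arc}, directed by the right-hand rule around $e$.

Going once around $e$ by the right-hand rule, through all its triangles and empty wedges, gives a closed walk in $\Gamma$, the \emph{meridian} of $e$. It traverses $f$ forward exactly when $\partial_2[e,f]=1$. Let $\mu$ be the matrix whose column $e$ is this circulation. For $y\in\R^E$,
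\begin{equation}\label{eq:mu}
(\mu y)[F]=\partial_2^\top y,\qquad(\mu y)[a]=y[e]\quad\text{for every wedge arc $a$ at $e$}.
\end{equation}
Both graphs have $O(n)$ edges and bounded degree. Both are connected, because $\calX$ is edge-connected.

\subsection{Drawing the Graphs}

A large tetrahedron may face a great many tiny ones across a narrow gap. To limit the interactions between them, we draw both graphs in the interiors of the tetrahedra, touching boundaries only at isolated points. In this section, \emph{coordinates} are barycentric coordinates. We use the following points:
\begin{itemize}
\item $x_{v,T}\in T$ has coordinate $0.7$ at the vertex $v$ and $0.1$ at the other three vertices.
\item $o_T$ and $o_f$ are centroids. For an exterior triangle $f\subset T$, $a_f$ is the midpoint of $o_f$ and $o_T$.
\item $p_{v,e}\in e$ has its coordinate at the endpoint $v$ uniformly random in $[0.7,0.9]$, and $q_e\in e$ has its coordinate at the tail of $e$ uniformly random in $[0.4,0.6]$. These choices are independent.
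\end{itemize}

To draw $G$, pick a tetrahedron $T_0$ in each cluster at $u$ and place the cluster at $x_{u,T_0}$. For each edge $e=[u,v]$, pick a tetrahedron $T(e)\supset e$. In its cluster at $u$, choose distinct tetrahedra $T_0,\dots,T_k=T(e)$ such that $T_{i-1}$ and $T_i$ share an edge $e_i\ni u$. The path of $e$ has the \emph{initial part}
\[
x_{u,T_0},\ p_{u,e_1},\ x_{u,T_1},\ \dots,\ p_{u,e_k},\ x_{u,T(e)} .
\]
It continues with the \emph{middle segment} to $x_{v,T(e)}$, and ends with a \emph{final part} built in the same way at $v$.

To draw $\Gamma$, place a tetrahedron $T$ at $o_T$ and an exterior triangle $f$ at $a_f$. The crossing arc of a triangle $f$ between $T$ and $T'$ follows $o_T,o_f,o_{T'}$. The crossing arc of an exterior triangle $f\subset T$ is the segment between $o_T$ and $a_f$. A wedge arc at $e$ from $f$ to $f'$ follows $a_f,q_e,a_{f'}$.

Each path has $O(1)$ segments. Each segment $g$ lies in one tetrahedron, its \emph{host}, whose diameter we denote by $h_g$. The hosts along a path have comparable diameters, and each tetrahedron hosts $O(1)$ segments, counted with multiplicity. Every segment has an endpoint whose four coordinates are all at least $0.1$. We fix such an endpoint and call the other one $\tip(g)$.

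For $0\le\theta\le1/2$, let $\Gamma_\theta$ be the drawing of $\Gamma$ with each $a_f$ replaced by $(1-\theta)o_f+\theta o_T$. Our drawing is $\Gamma_{1/2}$.

\begin{claim}\label{clm:same}
If $x$ is on the drawing of $G$, $x'$ is on $\Gamma_\theta$, and both lie in a tetrahedron $T$, then $\norm{x-x'}=\Omega(h_T)$. In particular the two drawings are disjoint.
\end{claim}

\begin{proof}
The point $x$ has a coordinate at least $0.7$ or two coordinates equal to $0.1$. All coordinates of $x'$ are at most $0.6$. On a crossing arc, three of them are at least $1/4$. On a wedge arc, two are at least $1/4$, and the other two are $t(\frac{1-\theta}3+\frac\theta4)$ and $t\frac\theta4$ for some $t\in[0,1]$; the former is at least twice the latter. So $x'$ never has two coordinates in $(1/15,2/15)$. Hence $x$ and $x'$ differ by at least $1/30$ in some coordinate. Coordinates are $O(1/h_T)$-Lipschitz on $T$.
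\end{proof}

\begin{lemma}[Separation]\label{lem:sep}
There are $\rho_1=O(1)$ and $\rho_2=N^{O(1)}$ such that w.h.p., for all segments $g$ of $G$ and $g'$ of $\Gamma$ and all $x\in g$, $x'\in g'$,
\begin{align}
\max\{\norm{x-\tip(g)},\norm{x'-\tip(g')}\}&\le\rho_1\norm{x-x'},\label{eq:sep1}\\
\max\{h_g,h_{g'}\}&\le\rho_2\norm{x-x'}.\label{eq:sep2}
\end{align}
\end{lemma}

\begin{proof}
If the hosts coincide, Claim~\ref{clm:same} gives both bounds. Otherwise $x'$ is not in the interior of the host $T$ of $g$. Suppose $x$ is a fraction $t$ of the way from $\tip(g)$ to the other endpoint. Then all its coordinates are at least $t/10$, so its distance to the boundary of $T$ is $\Omega(th_T)$, while $\norm{x-\tip(g)}\le th_T$. The same argument applies to $x'$. This proves \eqref{eq:sep1}.

By \eqref{eq:sep1}, the two tips are within $(1+2\rho_1)\norm{x-x'}$ of each other. Let $h=\max\{h_g,h_{g'}\}$, and let $p$ be the tip of a segment attaining it. For \eqref{eq:sep2}, it suffices to show that the other tip is at distance at least $h/N^{O(1)}$ from $p$.

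If $p$ is one of the random points, it is uniform on a segment of length $\Omega(h)$ and independent of the other tip. The distance is then below $hN^{-\gamma-3}$ with probability $O(N^{-\gamma-3})$, and we take a union bound over the $O(n^2)$ pairs of segments. Otherwise $p$ is some $x_{v,T}$, $o_T$, or $a_f$, or it is $o_f$ for a triangle in two tetrahedra. Then a ball of radius $\Omega(h)$ around $p$ is covered by the one or two tetrahedra containing $p$. The other tip is outside this ball or in one of these tetrahedra. By Claim~\ref{clm:same}, it is at distance $\Omega(h)$ in both cases.
\end{proof}

\subsection{Proof of Lemma \ref{lem:precond}}

\begin{lemma}[Linking identities]\label{lem:ident}
Every circulation $J$ of $\Gamma$ satisfies $\partial_2^\top\Lambda J=J[F]$. Moreover, $P_G\Lambda\mu=P_G$.
\end{lemma}

\begin{proof}
Both identities concern the values $z^\top\Lambda J$ for circulations $z$ and $J$, so we may deform the drawings as long as they stay disjoint.

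First move $\Gamma_{1/2}$ to $\Gamma_0$ through the drawings $\Gamma_\theta$, as Claim~\ref{clm:same} allows. A wedge arc now follows $o_f,q_e,o_{f'}$ on the surface of $\calX$. Push the vertex of each exterior triangle slightly off the triangle, to the side with no tetrahedron, extending its crossing arc. Push each wedge arc along, so that it runs just outside $f$, passes $e$ through its empty wedge, and runs just outside $f'$. For a small enough push, the wedge arcs are disjoint from $\calX$, and we never meet the drawing of $G$. Call the result $\Gamma_*$. It meets $\calX$ only in the segments from $o_T$ to $o_f$, whose points have three coordinates at least $1/4$.

Next straighten $G$. For each $e=[u,v]$, contract the initial part linearly to $u$ and the final part linearly to $v$, keeping the middle segment straight. During this motion every point stays in $\calX$ and has a coordinate at least $0.7$ or two coordinates at most $0.1$. So it avoids $\Gamma_*$. In the end each edge of $G$ is drawn as the corresponding edge of $\calX$.

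The drawing $\Gamma_*$ meets a triangle $f$ only at $o_f$, where the arc $f$ passes through it in the direction of its normal. So the linking number of the boundary of $f$ with $J$ is $J[f]$. This is the first identity.

In $\Gamma_*$, the meridian of $e$ avoids the line through $e$ and winds once around it. Shrink it linearly toward $q_e$ until it is tiny. It stays off that line. A point in the interior of a tetrahedron or triangle containing $e$ stays in that interior. Every other point stays close to a segment from $o_f$ to $q_e$ with $f\supset e$, and hence away from all other edges. So the meridian never meets the $1$-skeleton, and it ends up homotopic, in the complement of the $1$-skeleton, to the boundary of a small disc crossed positively by $e$ and by no other edge. Its linking number with a circulation $z$ of $G$ is therefore $z[e]$. Thus $z^\top\Lambda\mu=z^\top$ for all such $z$, which is the second identity.
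\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:precond}]
The image of $P_\Gamma$ consists of the vectors $R^{1/2}J$ with $J$ a circulation. Hence $MR^{1/2}\mu=P_G\Lambda\mu=P_G$, and so $\im(M)=\im(P_G)$. For any $y\in\R^E$,
\begin{align*}
y^\top(MM^\top)^\dagger y&=\min\{\norm{u}^2:Mu=P_Gy\}\\
&=\min\{J^\top RJ:\ J\text{ is a circulation},\ P_G\Lambda J=P_Gy\}.
\end{align*}
By \eqref{eq:bdcycle} and Lemma~\ref{lem:ident}, every feasible $J$ has $J[F]=\partial_2^\top\Lambda J=\partial_2^\top y$. So $J^\top RJ\ge y^\top\partial_2W\partial_2^\top y$. On the other hand, $J=\mu y$ is feasible. Each edge has $O(1)$ triangles and wedges, so \eqref{eq:mu} gives
\[
J^\top RJ=y^\top\partial_2W\partial_2^\top y+\norm{\mu y}^2\le y^\top\partial_2W\partial_2^\top y+O(\norm y^2).\qedhere
\]
\end{proof}

The same identities tell us how small a shift we will need.

\begin{lemma}[Spectral gap]\label{lem:gap}
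For every $F'\subseteq F$, the nonzero singular values of $\partial_2[:,F']$ are at least $N^{-O(1)}$.
\end{lemma}

\begin{proof}
Fix drawings satisfying \eqref{eq:sep2}. The entries of $\Lambda$ are then $O(\rho_2^2)$, so $\norm\Lambda\le N^{O(1)}$. Let $y\in\im(\partial_2[:,F'])$ and $u=\partial_2[:,F']^\top y$. The circulation $\mu y$ equals $u$ on $F'$. Take a spanning forest of the graph obtained from $\Gamma$ by deleting the arcs $F'$. Subtracting multiples of its fundamental cycles gives a circulation $J$ with $J[F']=u$ that is supported on $F'$ and the forest.

Removing a forest arc splits its tree in two. Conservation of flow on one of the two parts shows that the arc carries at most $\norm u_1$. Hence $\norm J=O(n)\norm u$. By Lemma~\ref{lem:ident}, $\partial_2[:,F']^\top\Lambda J=u$. Since $y$ is the shortest preimage of $u$, we get $\norm y\le\norm{\Lambda J}\le N^{O(1)}\norm u$.
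\end{proof}

\section{Computing a Graded Factorization}\label{sec:factor}

In this section we prove Lemma~\ref{lem:factor}. We assume that \eqref{eq:sep1} and \eqref{eq:sep2} hold.

\subsection{Expanding the Gauss Integral}

A \emph{dyadic cube} of side $s$, where $s$ is a power of two, is a translate of $[0,s)^3$ by a vector in $s\mathbb Z^3$. Two such cubes are \emph{close} if their centers are at $\ell_\infty$-distance at most $15s$. The parents of close cubes are close. A pair $(Q,Q')$ of cubes of side $s$ is \emph{admissible} if they are not close but their parents are. Their centers $o_Q,o_{Q'}$ are then at $\ell_\infty$-distance between $16s$ and $31s$. Every pair $(x,x')$ of distinct points lies in $Q\times Q'$ for exactly one admissible pair, and
\begin{equation}\label{eq:adm}
15s\le\norm{x-x'}\le56s .
\end{equation}

Write $x=o_Q+s\xi$, $x'=o_{Q'}+s\xi'$, and $w=(o_Q-o_{Q'})/s$. Then $\xi,\xi'\in[-\frac12,\frac12]^3$ and
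\[
\frac{x-x'}{\norm{x-x'}^3}=\frac{w+\xi-\xi'}{s^2\norm w^3}\,(1+t)^{-3/2},\qquad
t=\frac{2w\cdot(\xi-\xi')+\norm{\xi-\xi'}^2}{\norm w^2}.
\]
As a polynomial in $(\xi,\xi')$, $t$ has coefficients whose absolute values sum to at most $(4\sqrt3\norm w+12)/\norm w^2<1/2$. The $k$th coefficient of the binomial series of $(1+t)^{-3/2}$ has absolute value at most $k+1$. Truncate this series after $p$ terms. On $Q\times Q'$, the integrand of \eqref{eq:gauss}, including its constant factor, becomes
\begin{equation}\label{eq:expand}
s^{-2}\sum_{\alpha,\alpha',i,i'}\zeta_{\alpha,\alpha',i,i'}\;\xi^\alpha\,\xi'^{\alpha'}\,dx_i\,dx'_{i'}
\end{equation}
with error $O(p2^{-p}s^{-2})\norm{dx}\norm{dx'}$. Here $\alpha,\alpha'$ are multi-indices and $i,i'\in\{1,2,3\}$. There are $O(p^6)$ terms, and their coefficients are $O(1)$ and depend only on $w$.

We will choose $p=O(\log N)$ and $\rho=N^{O(1)}$ with $\rho\ge\max\{56\rho_2,N\}$. A segment $g$ is \emph{listed} in a dyadic cube $Q$ of side $s$ if it meets $Q$, the distance from $\tip(g)$ to $Q$ is at most $56\rho_1s$, and $h_g/\rho\le s\le\rho h_g$. Each segment is listed in $O(1)$ cubes at each of $O(\log N)$ scales. Rounding coordinates finds these cubes, and Appendix~\ref{app:cubes} finds them in total time $\Otil(n)$ without a rounding operation.

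We create a column $c=(Q,Q',\alpha,\alpha',i,i')$ for each admissible pair in which $Q$ lists a segment of $G$, and each term of \eqref{eq:expand}. Let $s_c$ be the side of $Q$ and $\zeta_c$ the coefficient of the term. Define
\[
U[e,c]=\frac{\zeta_c}{s_c}\sum_g\int_{g\cap Q}\xi^\alpha\,dx_i,\qquad
V[a,c]=\frac1{s_c}\sum_{g'}\int_{g'\cap Q'}\xi'^{\alpha'}\,dx'_{i'} .
\]
The sums run over the segments of $e$ listed in $Q$ and the segments of $a$ listed in $Q'$. There are $\Otil(n)$ columns, and each row has $\Otil(1)$ nonzeros. Each nonzero is a sum of $O(1)$ integrals of polynomials of degree $O(p)$, so $U$ and $V$ take $\Otil(n)$ time to compute. A segment $g$ contributes $O(\min\{1,h_g/s_c\})$ to an entry in column $c$.

\begin{claim}\label{clm:error}
Every entry of $\Lambda-UV^\top$ is $O(\rho_2^2\,p2^{-p}+\rho_2/\rho)$ in absolute value.
\end{claim}

\begin{proof}
An entry involves $O(1)$ pairs of segments $g,g'$. The matrix $UV^\top$ integrates \eqref{eq:expand} over those $(x,x')\in g\times g'$ whose admissible pair lists $g$ in $Q$ and $g'$ in $Q'$. By \eqref{eq:sep2} and \eqref{eq:adm}, we always have $s\ge\max\{h_g,h_{g'}\}/(56\rho_2)$. So the truncation error integrates to $O(\rho_2^2\,p2^{-p})$.

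Now consider a pair $(x,x')$ that is left out. By \eqref{eq:sep1} and \eqref{eq:adm}, the conditions on the tips hold, and we just saw that the lower bounds on $s$ hold. Hence $s>\rho\min\{h_g,h_{g'}\}$. Together with \eqref{eq:adm} and \eqref{eq:sep2}, this gives $\norm{x-x'}^2\ge\rho h_gh_{g'}/\rho_2$. Such pairs contribute $O(\rho_2/\rho)$ to \eqref{eq:gauss}.
\end{proof}

We fix $p$ and $\rho$ so that $\norm{\Lambda-UV^\top}\le N^{-\gamma}$.

\subsection{Grading the Columns}

For a column $c$ with cubes $(Q,Q')$, let $\calB_c(t)=\{x:\norm{x-o_Q}_\infty\le ts_c\}$. The box $\calB_c(32)$ contains both $Q$ and $Q'$. Define
\[
n_c=1+\big|\{T:\ T\text{ meets }\calB_c(64),\ s_c/N\le h_T\le s_c\}\big|,\qquad C_j=\{c:n_c\ge8^j\},
\]
and let $D$ be the least integer with $8^D>n+1$. A tetrahedron is counted at $O(\log N)$ scales, by $\Otil(1)$ columns at each. Hence
\begin{equation}\label{eq:total}
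\sum_cn_c=\Otil(n),
\end{equation}
and all the numbers $n_c$ can be computed in time $\Otil(n)$.

\begin{claim}\label{clm:moment}
For $q\in\{1,2\}$, the sum of $\min\{1,h_T/s_c\}^q$ over the tetrahedra $T$ meeting $\calB_c(64)$ is $O(n_c^{1-q/3})$.
\end{claim}

\begin{proof}
Tetrahedra with $h_T>s_c$ contribute $O(1)$ by Lemma~\ref{lem:pack}. Those with $h_T<s_c/N$ contribute at most $n/N\le1$. Fewer than $n_c$ remain. By Lemma~\ref{lem:pack}, the $k$th largest of them has $h_T/s_c=O(k^{-1/3})$. Now sum over $k$.
\end{proof}

\begin{claim}\label{clm:norm}
$U$ and $V$ satisfy condition 1 of Definition~\ref{def:graded}.
\end{claim}

\begin{proof}
Paths have $O(1)$ segments and tetrahedra host $O(1)$ segments. So Claim~\ref{clm:moment} with $q=2$ bounds the squared norm of column $c$ by $O(n_c^{1/3})$. This is $O(2^j)$ when $c\notin C_{j+1}$. By Cauchy--Schwarz, a matrix with at most $d$ nonzeros per row has squared norm at most $d$ times its largest squared column norm.
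\end{proof}

\subsection{Partitioning the Edges}

We cut the graphs along boxes of random size, a standard device in metric partitioning (see, e.g., \cite{CKR05}).

\begin{claim}\label{clm:partition}
For each $1\le j\le D$, w.h.p.\ we can find in time $\Otil(n)$ a partition of the edges of $G$ such that each piece uses $\Otil(1)$ columns of $U[:,C_j]$, and $\Otil(n/2^j)$ vertices are terminals. The same holds for $\Gamma$ and $V$.
\end{claim}

\begin{proof}
We argue for $G$; the proof for $\Gamma$ is identical. For $c\in C_j$, let $\calB_c=\calB_c(t_c)$ with $t_c$ uniform in $[32,64]$. Order $C_j$ by increasing $s_c$, breaking ties arbitrarily. Label each vertex with the first $c$ whose box contains its position, or with $\infty$ if there is none. This takes $\Otil(n)$ time: go through the boxes in order, and report and delete the vertices in each using a range tree \cite{BCKO08}.

Call an edge $e$ \emph{special} if its endpoints have different labels, or if some $c\in C_j$ has $U[e,c]\ne0$ while the tail of $e$ is outside $\calB_c$. Each special edge is a piece by itself. The other edges are grouped by the label of their endpoints.

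\emph{Terminals.} Every terminal is an endpoint of a special edge. A special edge has a segment with points both inside and outside some box $\calB_c$. For a given segment $g$ and column $c$, this has probability $O(\min\{1,h_g/s_c\})$, and it is impossible unless the host of $g$ meets $\calB_c(64)$. By Claim~\ref{clm:moment} with $q=1$ and by \eqref{eq:total}, the expected number of special edges is at most a constant times
\[
\sum_{c\in C_j}n_c^{2/3}\le2^{-j}\sum_{c\in C_j}n_c=\Otil(n/2^j).
\]
We repeat the construction $O(\log N)$ times and keep the outcome with the fewest special edges. By Markov's inequality, w.h.p.\ it has at most twice the expected number.

\emph{Columns.} A single edge uses $\Otil(1)$ columns, and the piece labeled $\infty$ uses no column of $C_j$. Consider the piece labeled $c$. If the path of one of its edges has a host of diameter at least $s_c$, then the host of its first segment meets $\calB_c$ and has diameter $\Omega(s_c)$. By Lemma~\ref{lem:pack} there are $O(1)$ such edges, and they use $\Otil(1)$ columns.

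Let $e$ be any other edge of the piece, and suppose $U[e,c']\ne0$ with $c'\in C_j$. Since $e$ is not special, its tail lies in $\calB_{c'}\cap\calB_c$. The definition of the label gives $s_{c'}\ge s_c$, and the listing rule gives $s_{c'}\le\rho s_c$. At each of these $O(\log N)$ scales, only $\Otil(1)$ columns have a box that meets $\calB_c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Claims~\ref{clm:error} and~\ref{clm:norm} give the error bound and condition 1. Let $\calP_j$ be the common refinement of the partitions of Claim~\ref{clm:partition} for the levels $j,\dots,D$. Then $\calP_j$ refines $\calP_{j+1}$ and satisfies condition 2. A terminal of $\calP_j$ is a terminal at one of these levels, so $\Otil(n/2^j)$ vertices are terminals. Each lies in $O(1)$ pieces, because the graph has bounded degree. Because the graph is connected, every piece has a terminal unless it is the only piece. This gives condition 3.
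\end{proof}

\section{Solver for Graded Systems}\label{sec:graded}

In this section we prove Lemma~\ref{lem:graded}. No geometry is involved.

\subsection{Reducing to a Smaller System}

The next lemma replaces $PU$ by a smaller matrix of the same form. It also supplies a nearly isometric map $\Theta$ that carries vectors back to the larger graph.

\begin{lemma}[Compression]\label{lem:compress}
Let $P$ be the cycle projection of a weighted graph with $m\le N^{O(1)}$ edges, and let $U$ be a matrix on its edges with $\norm U\le N^{O(1)}$. Suppose we are given an edge partition of size $\widehat m$ in which each piece uses at most $d=\Otil(1)$ columns. Let $\eta\le1/2$ with $1/\eta=\Otil(1)$, and let $\delta=N^{-\gamma}$ for a fixed $\gamma\ge1$.

In time $\Otil(m)$, w.h.p.\ we can compute a weighted graph with $\Otil(\widehat m)$ edges and cycle projection $\widehat P$, and a matrix $\widehat U$ on its edges with $\|\widehat U\|\le2\norm U+1$, such that some matrix $\Theta$ of cost $m$ satisfies:
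\begin{enumerate}
\item[(a)] the nonzero singular values of $\Theta$ lie in $[e^{-\eta},e^\eta]$;
\item[(b)] $\|\Theta^\top PU-\widehat P\widehat U\|\le\delta$;
\item[(c)] $\norm{(I-\Pi)PU}\le\delta$, where $\Pi$ is the projection onto $\im(\Theta)$.
\end{enumerate}
Each new edge belongs to a piece. It is a loop or joins two terminals of that piece, and its row of $\widehat U$ is supported on the columns used by that piece.
\end{lemma}

\begin{proof}
Let $B_i$ and $U_i$ be the rows of the incidence matrix $B$ and of $U$ in piece $i$. Let $S_i$ be its terminals, $L_i=B_i^\top B_i$, and $P_i=I-B_iL_i^\dagger B_i^\top$.

\emph{Construction.} By Theorem~\ref{thm:schur}, compute a graph on $S_i$ with $\Otil(|S_i|)$ edges whose incidence matrix $\widehat B_i$ satisfies $\widehat B_i^\top\widehat B_i\approx_\eta\Sc[L_i]_{S_i}$.

We also need a basis for the significant part of $P_iU_i$. Put $\nu=\delta/(2d\sqrt m)$, take a bound $u=N^{O(1)}$ on $\norm U+1$, and put $\delta'=\nu(\nu/u)^d$. Since $\log(1/\delta')=\Otil(1)$, Theorem~\ref{thm:lap} computes in nearly-linear time a matrix $\widetilde U_i$ with $\|\widetilde U_i-P_iU_i\|\le\delta'$ and at most $d$ nonzero columns. Run Gram--Schmidt on them, skipping any column within distance $\nu$ of the span of those already selected. This gives a matrix $O_i$ with $k_i\le d$ orthonormal columns and
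\begin{equation}\label{eq:gs1}
\norm{(I-O_iO_i^\top)P_iU_i}\le\sqrt d\,\nu+\delta'\le\delta/\sqrt m .
\end{equation}
The selected columns equal $O_iK_i$, where $K_i$ is triangular, has diagonal entries at least $\nu$, and has norm at most $u$. Comparing its determinant with the product of its singular values gives $\|K_i^{-1}\|\le(u/\nu)^d$. Therefore $\norm{(I-P_i)O_i}\le\delta'(u/\nu)^d=\nu$, and so
\begin{equation}\label{eq:gs2}
O_i^\top P_iO_i\approx_\eta I .
\end{equation}

In the new graph, piece $i$ consists of the edges of $\widehat B_i$ and $k_i$ loops. Let $\widehat B$ be the incidence matrix of the whole new graph. Define
\[
\Phi_i=\begin{pmatrix}B_iL_i^\dagger\widehat B_i^\top&P_iO_i\end{pmatrix},\qquad\Phi=\diag(\Phi_1,\Phi_2,\dots),\qquad\Theta=\Phi\widehat P .
\]
Thus $\Phi_i$ reroutes a flow on the sparse graph as an electrical flow in the piece, and maps the loops to cycles inside the piece.

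\emph{Proof of (a).} The two blocks of $\Phi_i$ have orthogonal images. By Fact~\ref{fact:schur}, the Gram matrix of the first block is $\widehat B_i\Sc[L_i]_{S_i}^\dagger\widehat B_i^\top$, which is $\approx_\eta$ the projection onto $\im(\widehat B_i)$. With \eqref{eq:gs2}, this shows that the nonzero singular values of $\Phi$ lie in $[e^{-\eta},e^\eta]$. Fact~\ref{fact:schur} also gives $\im(\widehat B_i^\top)\subseteq\im(L_i)$. Hence $B_i^\top\Phi_i=(\widehat B_i^\top\ \ 0)$, that is,
\begin{equation}\label{eq:conserve}
B^\top\Phi=\widehat B^\top .
\end{equation}
In particular $\ker(\Phi)\subseteq\im(\widehat P)$. So $\Theta$ vanishes on the orthogonal sum $\ker(\widehat P)\oplus\ker(\Phi)$. On its orthogonal complement, which is orthogonal to $\ker(\Phi)$, $\Theta$ agrees with $\Phi$. This proves (a).

\emph{Cost and proof of (b).} We have $\|B_iL_i^{\dagger/2}\|\le1$ and $\|L_i^{\dagger/2}\widehat B_i^\top\|\le2$. So replacing $L_i^\dagger$ by a matrix $Z_i\approx_{\delta''}L_i^\dagger$ changes $\Phi_i$ by $O(\delta'')$. By Theorem~\ref{thm:lap}, $\Phi$ and $\Theta$ have cost $m$. Let $\widetilde\Phi$ be such a block diagonal approximation with error at most $\delta/u$, and compute $\widehat U=\widetilde\Phi^\top U$ piece by piece. This takes at most $d$ products per piece, and $\widehat U$ has the stated support and norm. By \eqref{eq:conserve}, $B^\top\Theta=0$, so $P\Theta=\Theta$. Hence $\Theta^\top PU=\widehat P\Phi^\top U$, which proves (b).

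\emph{Proof of (c).} Let $z=PUv$ for a unit vector $v$, and let $z_i$ be its restriction to piece $i$. Since $z-Uv\in\im(B)$, we have $P_iz_i=P_iU_iv$, and so
\[
z_i=B_iL_i^\dagger r_i+P_iU_iv,\qquad\text{where }r_i=B_i^\top z_i\in\im(L_i).
\]
The vectors $r_i$ sum to $B^\top z=0$. A non-terminal vertex lies in only one piece, so $r_i$ is supported on $S_i$. By Fact~\ref{fact:schur}, there is a vector $y_i$ with $\widehat B_i^\top y_i=r_i$. Let $\hat z$ have the block $(y_i,\,O_i^\top P_iU_iv)$ on piece $i$. Then $\widehat B^\top\hat z=\sum_ir_i=0$, so $\Theta\hat z=\Phi\hat z$. On piece $i$, the vector $z-\Theta\hat z$ equals $P_i(I-O_iO_i^\top)P_iU_iv$. There are at most $m$ pieces, so \eqref{eq:gs1} gives $\norm{z-\Theta\hat z}\le\delta$.
\end{proof}

\subsection{Preconditioning by the Smaller System}

We now work in the setting of Lemma~\ref{lem:graded}, and subscripts denote levels. Put $\eta=1/(14D)$, and let $\delta$ be a sufficiently small inverse power of $N$.

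Level $0$ is the first input graph, with $P_0=P$ and $U_0=U$. To obtain level $j+1$, apply Lemma~\ref{lem:compress} to level $j$ and the matrix $U_j[:,C_{j+1}]$. For $j=0$ we use the partition $\calP_1$. For $j\ge1$, each edge at level $j$ belongs to a piece of $\calP_j$, and we group the edges by the pieces of $\calP_{j+1}$. Call the outputs $P_{j+1},U_{j+1},\Theta_j$.

By induction, each group touches only vertices of the corresponding original piece, and uses only columns of that piece. So conditions 2 and 3 of Definition~\ref{def:graded} hold for the grouped partition with the original bounds. In particular, logarithmic factors do not accumulate: level $j$ has $\Otil(n/2^j)$ edges, and $U_j$ has $\Otil(n/2^j)$ nonzeros. Also $\norm{U_j}\le2^j(\norm U+1)\le N^{O(1)}$. Building all levels takes $\Otil(n)$ time.

Do the same with the second graph to obtain $P'_j,V_j,\Theta'_j$. Put
\[
X_j=P_jU_j,\qquad Y_j=P'_jV_j,\qquad M_j=X_jY_j^\top .
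\]
By (a) and (b), every $C\subseteq C_j$ has $\norm{X_j[:,C]}\le e^{\eta j}(\norm{U[:,C]}+j\delta)$, and likewise for $Y_j$. Taking $C=C_j\setminus C_{j+1}$ and using condition 1, we can fix $\sigma_0\ge1$ with $\sigma_0=\Otil(1)$ such that
\begin{equation}\label{eq:drop}
\norm{M_j-X_j[:,C_{j+1}]\,Y_j[:,C_{j+1}]^\top}\le\eta\sigma_j\quad\text{for all $j<D$,}\qquad\text{where }\sigma_j=2^j\sigma_0 .
\end{equation}
Let $H_j=\sigma_j^2I+M_jM_j^\top$. Since $C_D=\emptyset$, we have $M_D=0$. Let $\Pi_j$ and $\Pi'_j$ be the projections onto $\im(\Theta_j)$ and $\im(\Theta'_j)$.

\begin{lemma}[Two-level bound]\label{lem:two}
For $0\le j<D$,
\[
\tfrac14e^{-6\eta}H_j^{-1}\pleq\sigma_{j+1}^{-2}(I-\Pi_j)+\Theta_jH_{j+1}^{-1}\Theta_j^\top\pleq e^{6\eta}H_j^{-1}.
\]
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{j+1}$, and drop the index $j$ from $\Theta,\Theta',\Pi,\Pi'$. Let
\[
\bar M=\Pi\,X_j[:,C_{j+1}]\,Y_j[:,C_{j+1}]^\top\Pi',\qquad\bar H=\sigma^2I+\bar M\bar M^\top .
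\]
For small enough $\delta$, \eqref{eq:drop} and (c) give $\|M_j-\bar M\|\le\eta\sigma$, and (b) gives $\|M_{j+1}-\Theta^\top\bar M\Theta'\|\le\eta\sigma$. Let $\widehat\Pi$ be the projection onto $\im(\Theta^\top)$. By (a), $\Theta^\top\Theta\approx_{2\eta}\widehat\Pi$ and $\Theta'\Theta'^\top\approx_{2\eta}\Pi'$. Using Fact~\ref{fact:perturb} and $\bar M\Pi'=\bar M$, we get
\[
H_{j+1}\approx_{2\eta}\sigma^2I+\Theta^\top\bar M\Theta'\Theta'^\top\bar M^\top\Theta\approx_{2\eta}\sigma^2(I-\widehat\Pi)+\Theta^\top\bar H\Theta .
\]
The matrix $\bar H$ preserves $\im(\Pi)$ and acts as $\sigma^2$ on $\ker(\Pi)$. The map $\Theta$ is a bijection from $\im(\widehat\Pi)$ to $\im(\Pi)$, and it vanishes on $\ker(\widehat\Pi)$. Inverting the last display therefore gives
\[
\Theta H_{j+1}^{-1}\Theta^\top\approx_{4\eta}\Theta(\Theta^\top\bar H\Theta)^\dagger\Theta^\top=\Pi\bar H^{-1}\Pi .
\]
Adding $\sigma^{-2}(I-\Pi)$ to both sides and using Fact~\ref{fact:perturb} again,
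\[
\sigma^{-2}(I-\Pi)+\Theta H_{j+1}^{-1}\Theta^\top\approx_{4\eta}\bar H^{-1}\approx_{2\eta}(\sigma^2I+M_jM_j^\top)^{-1}.
\]
Finally, $H_j\pleq\sigma^2I+M_jM_j^\top\pleq4H_j$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:graded}}

The recursion below is a degree-two Chebyshev cycle, in the style of the algebraic multilevel iteration of Axelsson and Vassilevski \cite{AV89} and of recursive preconditioning for Laplacians \cite{ST14}.

We first pass to operators that we can apply exactly. The matrices $H_j$ and $\Theta_j$ have cost $n/2^j$. Fix approximations $\widetilde H_j$ and $\widetilde\Theta_j$, with $\widetilde H_j$ symmetric and $\widetilde H_D=\sigma_D^2I$. By (a), the eigenvalues of $I-\Theta_j\Theta_j^\top$ on $\im(\Pi_j)$ are at most $1/2$ in absolute value. So for $k=O(\log N)$, the PSD matrix
\[
\Delta_j=\sigma_{j+1}^{-2}\big(I-\widetilde\Theta_j\widetilde\Theta_j^\top\big)^{2k}
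\]
approximates $\sigma_{j+1}^{-2}(I-\Pi_j)$ to any desired inverse power of $N$. All eigenvalues of every $H_j$ lie in $[1,N^{O(1)}]$. Hence, for accurate enough approximations, $\widetilde H_j\approx_{1/2}H_j$ and Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:chain}
\tfrac14e^{-7\eta}\widetilde H_j^{-1}\pleq\Delta_j+\widetilde\Theta_j\widetilde H_{j+1}^{-1}\widetilde\Theta_j^\top\pleq e^{7\eta}\widetilde H_j^{-1}.
\end{equation}
Each of $\widetilde H_j,\Delta_j,\widetilde\Theta_j,\widetilde\Theta_j^\top$ can be applied in time $\Otil(n/2^j)$.

We now define symmetric matrices $Z_j$ and numbers $0<a_j\le1$ such that
\begin{equation}\label{eq:inv}
a_j\widetilde H_j^{-1}\pleq Z_j\pleq\widetilde H_j^{-1}.
\end{equation}
Start with $Z_D=\sigma_D^{-2}I$ and $a_D=1$. Given level $j+1$, put $\ell=e^{-14\eta}a_{j+1}/4$ and
\[
Z'=e^{-7\eta}\big(\Delta_j+\widetilde\Theta_jZ_{j+1}\widetilde\Theta_j^\top\big),\qquad
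Z_j=\frac{4\big((1+\ell)Z'-Z'\widetilde H_jZ'\big)}{(1+\ell)^2},\qquad
a_j=\frac{4\ell}{(1+\ell)^2}.
\]
Since $\Delta_j$ is PSD, \eqref{eq:chain} and \eqref{eq:inv} for $j+1$ show that the eigenvalues of $\widetilde H_j^{1/2}Z'\widetilde H_j^{1/2}$ lie in $[\ell,1]$. The eigenvalues of $\widetilde H_j^{1/2}Z_j\widetilde H_j^{1/2}$ are their images under $x\mapsto4x(1+\ell-x)/(1+\ell)^2$. This function maps $[\ell,1]$ onto $[a_j,1]$, which proves \eqref{eq:inv} for $j$. Moreover,
\[
\frac1{a_j}=\frac1{4\ell}+\frac12+\frac\ell4\le\frac{e^{1/D}}{a_{j+1}}+1,
\]
so $1/a_0\le e(D+1)$.

Applying $Z_j$ takes two applications of $Z'$ and one of $\widetilde H_j$. Its runtime $t_j$ thus satisfies $t_j\le2t_{j+1}+\Otil(n/2^j)$. Since $D=O(\log n)$, we get $t_0=\Otil(n)$.

Finally, $I+M_0M_0^\top\pleq H_0\pleq\sigma_0^2(I+M_0M_0^\top)$. So $Z_0/2$ satisfies the hypothesis of Fact~\ref{fact:rich} for $I+M_0M_0^\top$, with $\kappa=O(\sigma_0^2D)=\Otil(1)$. This proves Lemma~\ref{lem:graded}. \qed

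\section{Proof of Theorem \ref{thm:main}}\label{sec:final}

Here $\calX$ need not be edge-connected, and all boundary operators and Laplacians are those of $\calK$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:gap} in each edge-connected component of $\calX$, with $F'$ the triangles of $\calK$ in that component. Since the weights are at least $1/N$, the nonzero eigenvalues of $\Lup$ are at least $N^{-O(1)}$. The same holds for $\Ldown$, because the nonzero eigenvalues of the graph Laplacian $\partial_1\partial_1^\top$ are at least $4/n^2$ \cite{Moh91}. So we can fix $\tau=N^{-O(1)}$ such that every nonzero eigenvalue of $L_1$ is at least $10\tau$. Since $\Lup\Ldown=0$,
\begin{equation}\label{eq:split}
L_1+\tau I=\tau\,(I+\Lup/\tau)(I+\Ldown/\tau).
\end{equation}

For the first factor, give each triangle of $\calK$ its weight divided by $\tau$, and give the other triangles of $\calX$ weight zero. The matrix $A$ of Theorem~\ref{thm:shift} is then block diagonal, with blocks $I+\Lup/\tau$ and $I$. Applying that theorem with $N/\tau$ in place of $N$ shows that $(I+\Lup/\tau)^{-1}$ has cost $n$.

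For the second factor, the Woodbury identity gives
\[
(I+\Ldown/\tau)^{-1}=I-\partial_1^\top\big(\partial_1\partial_1^\top+\tau W_0^{-1}\big)^{-1}\partial_1 .
\]
Take the $1$-skeleton of $\calK$ with unit weights, and join a new vertex to each vertex $v$ by an edge of weight $\tau/W_0[v,v]$. Deleting the column of the new vertex does not change the image of the incidence matrix, and leaves a matrix with Gram matrix $\partial_1\partial_1^\top+\tau W_0^{-1}$. So the matrix above is the principal submatrix of this graph's cycle projection on the edges of $\calK$. It therefore has cost $n$.

By \eqref{eq:split}, $(L_1+\tau I)^{-1}$ has cost $n$. The eigenvalues of $L_1(L_1+\tau I)^{-2}L_1$ on $\im(L_1)$ lie in $[(10/11)^2,1]$. Hence an accurate enough approximation $Z$ of $(L_1+\tau I)^{-1}$ satisfies
\[
\norm{\Pi_1-L_1Z^2L_1}\le1/2 .
\]
Starting from $x=0$, repeat
\[
x\leftarrow x+Z^2L_1(b-L_1x).
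\]
The residual $r=\Pi_1b-L_1x$ lies in $\im(L_1)$, and $L_1(b-L_1x)=L_1r$. So a step replaces $r$ by $(\Pi_1-L_1Z^2L_1)r$. After $\lceil\log_2(1/\eps)\rceil$ steps, each taking $\Otil(n)$ time, we have $\norm r\le\eps\norm{\Pi_1b}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hodge}]
Output $\Lup\tilde x$, $\Ldown\tilde x$, and $b-L_1\tilde x$. The errors of the first two are the projections of $L_1\tilde x-\Pi_1b$ onto $\im(\partial_2)$ and $\im(\partial_1^\top)$. The error of the third is $\Pi_1b-L_1\tilde x$.
\end{proof}

\appendix

\section{Missing Linear Algebra Proofs}\label{app:la}

\begin{proof}[Proof of Fact~\ref{fact:schur}]
The supremum of $2u^\top\phi-\phi^\top L\phi$ over $\phi$ is $u^\top L^\dagger u$ if $u\in\im(L)$, and is infinite otherwise. If $u$ is supported on $S$, maximizing first over the entries outside $S$ gives the same expression with $\Sc[L]_S$ in place of $L$.
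\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:rich}]
The eigenvalues of $A$ and $Z$ lie between $N^{-O(1)}$ and $N^{O(1)}$. So we can choose symmetric approximations $\widetilde A$ of $A$ and $\widetilde Z$ of $Z/2$ such that $(4\kappa)^{-1}\widetilde A^{-1}\pleq\widetilde Z\pleq\widetilde A^{-1}$ and $\|\widetilde A^{-1}-A^{-1}\|\le N^{-\gamma}/2$. Then
\[
\widetilde A^{-1}-\sum_{i=0}^{k-1}(I-\widetilde Z\widetilde A)^i\widetilde Z=\widetilde A^{-1/2}\big(I-\widetilde A^{1/2}\widetilde Z\widetilde A^{1/2}\big)^k\widetilde A^{-1/2}.
\]
The right side has norm at most $N^{-\gamma}/2$ for some $k=O(\kappa\log N)$. The sum is symmetric and can be applied with $O(k)$ products by $\widetilde A$ and $\widetilde Z$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:perturb}]
The two quadratic forms at $x$ are the squared norms of the vectors $(\sigma x,M^\top x)$ and $(\sigma x,M'^\top x)$. These vectors have norm at least $\sigma\norm x$ and differ by at most $\eta\sigma\norm x$. So their norms are within a factor $1+\eta\le e^\eta$ of each other.
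\end{proof}

\section{Locating Dyadic Cubes}\label{app:cubes}

In each tetrahedron $T$, mark its centroid and the tips of the segments it hosts. Section~\ref{sec:factor} needs the dyadic cubes of side $s\in[h_T/\rho,\rho h_T]$ within distance $O(s)$ of a marked point of $T$, along with their parents. We find them in time $\Otil(n)$ using only arithmetic and comparisons.

Scale and translate $\calX$ so that it lies in $[0,1)^3$ and has diameter $\Theta(1)$. Since $\calX$ is edge-connected, every $h_T$ is at least $2^{-O(n)}$. So there are $O(n+\log N)$ relevant scales, up to a top scale $\Theta(\rho)$.

We store cubes in a search tree, keyed by side and corner, and keep the stored set closed under taking parents up to the top scale. From a stored cube we can move to its parent, a child, or a neighbor of the same side. The parent of a neighbor is the parent of the current cube or a neighbor of that parent. So a move takes $O(1)$ tree operations, plus $O(1)$ for each newly stored cube.

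Descend from the top scale to the cube of side $\Theta(h_T)$ containing the centroid of some tetrahedron $T$. From there, $O(\log N)$ moves reach all cubes needed for $T$, and $O(1)$ moves reach the corresponding cube of any tetrahedron sharing an edge with $T$. Traversing $\calX$ takes $O(n\log N)$ moves.

It remains to count the stored cubes. Each one of side $s$ is within $O(s)$ of a marked point of some $T$ with $h_T\le\rho s$. The pairs $(T,s)$ with $s\le h_T\le\rho s$ account for $O(n\log N)$ cubes. For the rest, fix $s$ and split the tetrahedra of diameter less than $s$ into edge-connected components. A component is within $O(s)$ of only $O(1+\sum_Th_T/s)$ cubes of side $s$, where the sum is over its tetrahedra. Summed over all components and scales, the terms $h_T/s<1$ give $O(n)$. Each component is either all of $\calX$ or shares an edge with a tetrahedron of diameter in $[s,O(s)]$. So there are $O(n+\log N)$ components over all scales. In total, $O(n\log N)$ cubes are stored.

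\end{document}
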